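\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}
\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}\newcommand{\cC}{\mathcal C}\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\bT}{\mathbb T}\newcommand{\bI}{\mathbb I}
\newcommand{\ba}{\mathbf a}\newcommand{\bk}{\boldsymbol\kappa}\newcommand{\wt}{\widetilde}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\pr}{\mathrm{pr}}\newcommand{\val}{\mathrm{val}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Ad}{\mathrm{Ad}}

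\title{$p$-adic families of modular forms on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct Hida families and small slope Coleman families of cuspidal quaternionic modular forms on $G_2$, in which the Fourier coefficients vary $p$-adically with the weight. The prime and the tame level are arbitrary. The families are obtained by deforming exceptional theta series, and a $q$-expansion principle is proved by estimating $U_p$ at all $p$-adic cusps.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we show that the Fourier coefficients of cusp forms on the split group $G=G_2$ vary in $p$-adic analytic families. The forms are those of Gross--Wallach and Gan--Gross--Savin \cite{GW,GGS}. They have a weight $\ell$, and in level one their Fourier coefficients are indexed by totally real cubic rings. They are not holomorphic, and $G$ has no Shimura variety.

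Fix a prime $p$, an isomorphism $\C\cong\C_p$ and a compact open subgroup $K^p\subset G(\A_f^p)$. Call a character $\kappa$ of $\Z_p^\times$ \emph{arithmetic}, and write $\kappa=(\ell,\chi)$, if $\kappa(x)=x^\ell\chi(x)$ with $\ell\geq6$ even and $\chi$ of finite order. We use the following objects, which are defined in \S\ref{sec:setup}:
\begin{enumerate}
\item[--] the space $S_\kappa$ of cusp forms of weight $\ell$, tame level $K^p$ and nebentypus $\chi$,
\item[--] the operator $U$ at $p$, which on cubic rings corresponds to $A\mapsto\Z+pA$, the subspace $S_\kappa^{\leq h}$ on which it has slopes at most $h$, and $S_\kappa^\ord=S_\kappa^{\leq0}$,
\item[--] the Fourier expansion $\ba(\varphi)$ of $\varphi\in S_\kappa$, a function on an index set $I$ independent of $\kappa$,
\item[--] the space $\cF(R)$ of bounded functions $I\to R$, with its sup norm.
\end{enumerate}
Let $\cO\subset\C_p$ be the ring of integers of a finite extension of the completed maximal unramified extension of $\Q_p$, and put $\Lambda=\cO[[1+2p\Z_p]]$. Fix a character of the torsion subgroup of $\Z_p^\times$, and identify the points of $\Lambda$ with the characters of $\Z_p^\times$ extending it. The module of \emph{ordinary $\Lambda$-adic cusp forms} is
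\[
\cM^\ord=\{F\in\cF(\Lambda): F_\kappa\in\ba(S_\kappa^\ord)\text{ for all but finitely many arithmetic points }\kappa\}.
\]

\begin{thm}\label{thm:main}
If $\cO$ is sufficiently large, the following hold.
\begin{enumerate}
\item $\cM^\ord$ is free of finite rank $r$ over $\Lambda$. It is stable under $U$ and the Hecke operators away from $p$.
\item At every arithmetic point $\kappa$, the map $\ba$ is injective on $S_\kappa^\ord$, and specialization
\[
\cM^\ord\otimes_{\Lambda,\kappa}\C_p\longrightarrow\cF(\C_p)
\]
is injective with image containing $\ba(S_\kappa^\ord)$. Outside a finite set $\Sigma$ of points, the image equals $\ba(S_\kappa^\ord)$, so that $\dim S_\kappa^\ord=r$.
\item There is a constant $c$ such that, given arithmetic points $\kappa$ and $\kappa'\notin\Sigma$ and $\varphi\in S_\kappa^\ord$, there exists $\varphi'\in S_{\kappa'}^\ord$ with
\[
\|\ba(\varphi)-\ba(\varphi')\|\leq p^c\,\|\ba(\varphi)\|\sup_{x\in\Z_p^\times}|\kappa(x)-\kappa'(x)|.
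\]
\end{enumerate}
\end{thm}

For positive slopes, we replace $\Lambda$ by the ring $\cO(B)$ of analytic functions over $\C_p$ on a small closed disc $B$ of characters. We define $\cM_B^{\leq h}\subset\cF(\cO(B))$ as above, with $S_\kappa^{\leq h}$ in place of $S_\kappa^\ord$.

\begin{thm}\label{thm:slope}
Let $\kappa_0=(\ell_0,\chi_0)$ be arithmetic and $0\leq h<(\ell_0-4)/2$. Then $\ba$ is injective on $S_{\kappa_0}^{\leq h}$. For every sufficiently small disc $B$ around $\kappa_0$, the module $\cM_B^{\leq h}$ is Hecke stable and free of finite rank. For each $\varphi\in S_{\kappa_0}^{\leq h}$, it contains an $F$ with $F_{\kappa_0}=\ba(\varphi)$ and $F_\kappa\in\ba(S_\kappa^{\leq h})$ at every arithmetic $\kappa\in B$.
\end{thm}

Write $(R,\cM)$ for $(\Lambda,\cM^\ord)$ or $(\cO(B),\cM_B^{\leq h})$. Let $\bT\subset\mathrm{End}_R(\cM)$ be the $R$-algebra generated by $U$ and a commuting set of Hecke operators away from $p$.

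\begin{cor}\label{cor:eigen}
Let $\varphi$ be an eigenform for these operators, in $S_{\kappa_0}^\ord$ or in $S_{\kappa_0}^{\leq h}$ respectively. There exist a domain $\bI$ finite over $R$, a point $x_0$ of $\bI$ above $\kappa_0$, and a nonzero eigenvector $F\in\cM\otimes_R\bI$ whose eigenvalues specialize at $x_0$ to those of $\varphi$. At all but finitely many points $x$ of arithmetic weight, $F_x$ is the Fourier expansion of a nonzero classical eigenform. If $R\to\bT$ is unramified at the point given by $\varphi$, then after extending scalars to $\C_p$ one can take $F_{x_0}=\ba(\varphi)$.
\end{cor}

Let us compare these statements with what was known. For holomorphic forms they are due to Hida, Wiles and Coleman \cite{Hi86,Wi,Col}, and to Hida \cite{Hi02} in higher rank in the ordinary case. The cohomological eigenvarieties of \cite{Em,Ur,Han} exist for $G_2$, and Mundy \cite{Mu} uses Urban's. They interpolate Hecke eigenvalues, but they give no access to Fourier coefficients. The arithmetic of these coefficients has been studied one weight at a time. Pollack proves algebraicity on $G_2$ in even weights $\ell\geq6$ \cite{P3}, and on the groups of types $F_4$ and $E_n$ in \cite{P4}. To our knowledge, it has been open whether the Fourier coefficients of cusp forms on $G_2$ can be interpolated across weights. Our results cover the weights of \cite{P3}. We do not treat odd $\ell$ or $\ell\leq4$, and we do not prove that $\Sigma$ is empty.

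In the holomorphic case, one moves a form to other weights by multiplying it by an Eisenstein family. This is not possible here, because quaternionic forms do not form a ring. We use instead Pollack's theorem that every cusp form is a sum of theta series with coefficients $\sum_wA(w)t(w)^{\ell-4}$, where $A(w)$ is a Fourier coefficient of the minimal form on $E_8$ and $t$ is a quadratic polynomial. Cutting this sum according to the $p$-adic value of $t(w)$ only changes the vector in the minimal representation. The exponent can therefore be deformed while staying in the closure of the classical forms. Interpolating theta series on definite groups is an idea that goes back to Hida \cite{Hi88}.

Two further points need an argument. First, $\ba$ sees only the abelian part of the Fourier expansion at a single $p$-adic cusp, so its injectivity is not formal. We prove it in \S\ref{sec:qexp}. Second, positive slopes require a compact operator. In \S\ref{sec:coleman} we match a power of $U$ with a compact Hecke operator on the definite group $F_4$.

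\section{Notation and review of modular forms on $G_2$ and exceptional theta series}

\subsection{Notation}
We write $|\cdot|$ and $\val$ for the absolute value and valuation of $\C_p$, with $\val(p)=1$. Characters of $\Z_p^\times$ are extended to $\Q_p^\times$ by $p\mapsto1$. For a rational point $\gamma$ of a group, $\gamma^p$ is its image in the $\A_f^p$-points. Let $\psi$ be the standard character of $\Q\backslash\A$.

Let $P=MN$ be the Heisenberg parabolic of the Chevalley group $G$, and let $Z$ be the center of $N$. Let $W$ be the dual of $N/Z$, which is the space of binary cubic forms. Each $w\in W$ gives a character $\psi_w$ of $N$, and $M$ acts on the right by $\psi_{wm}(n)=\psi_w(mnm^{-1})$. We identify $M$ with $\GL(2)$ so that $W=\mathrm{Sym}^3\otimes\det^{-1}$. Then $M$ acts on $Z$ by $\nu=\det$. Put
\[
M_0=M(\Z_p),\qquad N_0=N(\Z_p),\qquad z=\mathrm{diag}(p,p)\in M,
\]
and let $W_0\subset W(\Q_p)$ be the lattice of characters trivial on $N_0$. The element $z$ acts on $W$ by $p$. It gives a grading $\mathfrak g=\bigoplus_{i=-2}^2\mathfrak g_i$ of the Lie algebra, with $\Ad(z)=p^i$ on $\mathfrak g_i$, and $[N_0:zN_0z^{-1}]=p^6$.

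\subsection{Review of modular forms on $G_2$}
See \cite{GGS,P1} and \cite[\S3]{P4} for details. Let $S_\ell$ be the space of cuspidal quaternionic modular forms of weight $\ell$ and arbitrary level. It is an admissible representation of $G(\A_f)$, namely the multiplicity space of the quaternionic discrete series $\pi_\ell$ in the cusp forms. The infinitesimal character of $\pi_\ell$ is that of the representation $V_\ell$ of highest weight $(\ell-2)\beta$, where $\beta$ is the highest root.

For $0\neq w\in W(\Q)$, the $\psi_w$-coefficient of $\varphi\in S_\ell$ is the product of an explicit archimedean function and a function $a_\varphi(w,g)$ of $g\in G(\A_f)$. The formula for the archimedean function gives
\begin{equation}\label{eq:equiv}
a_\varphi(w,ng)=\psi_w(n)a_\varphi(w,g),\qquad a_\varphi(w,\gamma g)=\nu(\gamma)^{-\ell-1}a_\varphi(w\gamma,g)
\end{equation}
for $n\in N(\A_f)$ and $\gamma\in M(\Q)$ with $\nu(\gamma)>0$. If $a_\varphi(w,g)=0$ for all $w$ and all $g\in G(\A_f)$, then $\varphi=0$.

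\subsection{Review of Pollack's theta series}
Let $J$ be the positive definite exceptional Jordan algebra, $J^0$ its trace zero part, and $H=\mathrm{Aut}(J)$. The group $H$ has type $F_4$, is compact at $\infty$, and is split at all primes. It forms a dual pair with $G$ inside the quaternionic group $\wt G$ of type $E_8$. Let $\wt P=\wt M\wt N$ be the Heisenberg parabolic of $\wt G$, and let $\wt W=\Q\oplus J\oplus J\oplus\Q$ be the dual of $\wt N/Z$. We have $M\times H\subset\wt M$, and $\nu$ extends to $\wt M$ trivially on $H$. As a representation of $M\times H$,
\[
\wt W=W\oplus(J^0)^2,
\]
with the standard action of $M$ on pairs. The projection $\pr:\wt W\to W$ is restriction of characters. Let $\Omega\subset\wt W\setminus\{0\}$ be the cone of rank one elements.

The minimal modular form on $\wt G$ has weight $4$ and level one. Its Fourier coefficient at $w\neq0$ and $g=1$ is $\sigma_4(d_w)$ if $w\in\Omega$ is integral of content $d_w$, and is zero otherwise \cite{Gan,P2}. We apply the Iwasawa decomposition, strong approximation for the derived group of $\wt M$, and the analogue of \eqref{eq:equiv}. This shows that its coefficient at $w\in\Omega(\Q)$ and $g\in\wt G(\A_f)$ is $A(w,g)=\prod_qA_q(w,g_q)$, with
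\begin{equation}\label{eq:Aq}
A_q(w,nmu)=\psi_w(n)\,|\nu(m)|_q^5\,\sigma_q(wm),\qquad n\in\wt N(\Q_q),\ m\in\wt M(\Q_q),\ u\in\wt G(\Z_q).
\end{equation}
Here $\sigma_q(w)=1+q^4+\dots+q^{4j}$ if $w\in\wt W(\Z_q)$ has content $q^j$, and $\sigma_q(w)=0$ if $w$ is not integral. Put $A^p=\prod_{q\neq p}A_q$.

Let $\Xi$ be the cone of highest weight vectors in the $273$-dimensional summand of $\wedge^2J^0$. Its elements are decomposable, and the corresponding planes in $J^0$ are called \emph{amber}. For $\xi\in\Xi$ and $w\in\wt W$ with component $(b,c)\in(J^0)^2$, put $t_\xi(w)=\langle b\wedge c,\xi\rangle$, using the trace form. Then $t_\xi(wm)=\nu(m)t_\xi(w)$ for $m\in M$.

\begin{thm}[Pollack]\label{thm:Pollack}
Let $k\geq2$ be even. For $g_0\in\wt G(\A_f)$ and $\xi\in\Xi(\C)$, there exists $\theta_k(g_0,\xi)\in S_{k+4}$ whose coefficient at $(w_0,g)$ is
\[
\sum_{w\in\Omega(\Q),\ \pr(w)=w_0}A(w,gg_0)\,t_\xi(w)^k.
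\]
These forms span $S_{k+4}$.
\end{thm}

This is \cite[\S\S5, 7, 8]{P3}, and the level one formula is Theorem 1.2.1 there. Up to a scalar, $\theta_k(g_0,\xi)$ is the theta lift of the algebraic modular form on $H$, of small level, that has value $\xi^{\otimes k}$ at $1$ and is supported on one double coset. The sum is finite, because $\pr^{-1}(w_0)\cap\Omega(\mathbb R)$ is compact for $w_0\neq0$ and $A(\cdot,gg_0)$ is supported on a lattice. Since $\Xi(\Q_p)$ is Zariski dense in $\Xi$, it suffices to take $\xi\in\Xi(\Q_p)$, and we always do so.

Put $\Omega_p=\Omega(\Q_p)$ and $\Omega^0=\Omega_p\cap\ker(\pr)$. For positive slopes we also need the following result of Magaard and Savin \cite[\S\S6--7]{MS}. One has
\begin{equation}\label{eq:MS}
\Omega^0=\Omega^1\sqcup\Omega^2,
\end{equation}
where $\Omega^1$ consists of pairs $(b,c)$ spanning a line, and $\Omega^2$ is the set of all bases of amber planes. The group $H(\Q_p)$ is transitive on amber planes, and their stabilizers are maximal parabolic subgroups.

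\section{Fourier expansions at the ordinary cusp}

\subsection{The setup}\label{sec:setup}
For $\kappa=(\ell,\chi)$, let $S_\kappa\subset S_\ell$ be the space of forms fixed by $K^pN_0$ on which $M_0$ acts by $\chi\circ\nu$. Define
\[
U\varphi=p^{2\ell-4}\sum_{n\in N_0/zN_0z^{-1}}nz\cdot\varphi,
\]
with $z$ acting at $p$. For $s\geq1$, let $K(s)\subset G(\Z_p)$ be the preimage of $N(\Z/p^s)$. The space $S_\kappa$ is the union of the finite dimensional $U$-stable spaces $S_\kappa\cap S_\ell^{K(s)}$. Let $S_\kappa^{\leq h}$ be the sum of the generalized eigenspaces for the eigenvalues of valuation at most $h$.

If $\chi$ is trivial on $1+p^s\Z_p$, then
\begin{equation}\label{eq:level}
S_\kappa^{\leq h}\subset S_\ell^{K^pK(s)}.
\end{equation}
Indeed, an $N_0$-invariant vector with zero image in the Jacquet module along $N$ is killed by a power of $U$. On the other hand, the finite slope $K(s)$-invariant vectors surject onto the $(K(s)\cap M)$-invariants of the Jacquet module \cite[\S\S3.3, 4.1]{Cas}.

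Put
\[
I=\big((W(\Q)\cap W_0)\setminus\{0\}\big)\times G(\A_f^p)/K^p,
\]
and let $\ba(\varphi)$ be the restriction of $a_\varphi$ to $I$, with $g_p=1$. The Hecke operators away from $p$ act on $\cF(R)$ by right translation. For $\gamma\in\GL(2,\Z[1/p])$ with $W_0\gamma\subset W_0$, define
\[
([\gamma]F)(w,g)=F(w\gamma,(\gamma^p)^{-1}g).
\]
These operators have norm at most $1$ and commute with $[z]$. By \eqref{eq:equiv}, $\ba(U\varphi)=[z]\ba(\varphi)$, so we write $U=[z]$ on $\cF(R)$.

\subsection{Theta series with test functions at $p$}
Let $\cC$ be the span of the functions $A_p(\cdot,g)$ on $\Omega_p$, for $g\in\wt G(\Q_p)$. Put $(S\Phi)(w)=\Phi(pw)$.

\begin{lem}\label{lem:C}
The functions in $\cC$ are $p$-adically bounded and have bounded support. The space $\cC$ is stable under translation by $\wt M(\Q_p)$ and under multiplication by locally constant functions on $\wt W(\Q_p)$. Moreover,
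\[
(S-1)(S-p^4)\,\cC\subset C_c^\infty(\Omega_p)\subset\cC.
\]
\end{lem}
\begin{proof}
Boundedness and stability under $\wt M(\Q_p)$ follow from \eqref{eq:Aq}. We have $A_p(w,ng)=\psi_w(n)A_p(w,g)$, and a locally constant function on a lattice is a finite linear combination of additive characters. This gives the multiplication property. Any compact subset of $\Omega_p$ lies in the set where some $\sigma_p(p^jw)$ is nonzero, so $C_c^\infty(\Omega_p)\subset\cC$. Finally, by \eqref{eq:Aq}, $(S-1)(S-p^4)\Phi$ vanishes near $0$ for $\Phi\in\cC$, and $\Omega_p\cup\{0\}$ is closed.
\end{proof}

A \emph{tame datum} is a double coset $v=K^pg_0^p\,\wt G(\widehat\Z^p)=\bigsqcup_ig_i\wt G(\widehat\Z^p)$. For a bounded $R$-valued function $\Psi$ on $\Omega_p$ with bounded support, put
\[
\vartheta_v(\Psi)(w_0,g)=\sum_{w\in\Omega(\Q),\ \pr(w)=w_0}\ \sum_iA^p(w,gg_i)\,\Psi(w),\qquad(w_0,g)\in I.
\]
The values of $A^p$ lie in $\cO$. Hence $\vartheta_v(\Psi)\in\cF(R)$ and $\|\vartheta_v(\Psi)\|\leq\|\Psi\|$. The result depends only on the restriction of $\Psi$ to $\pr^{-1}(W_0)$.

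Write $(y\Psi)(w)=\Psi(wy)$ for $y\in\wt M(\Q_p)$. For $\gamma$ as in \S\ref{sec:setup} we have $|\nu(\gamma)|_q=1$ for all $q\neq p$, so \eqref{eq:Aq} gives
\begin{equation}\label{eq:U}
\vartheta_v(\gamma\Psi)=[\gamma]\vartheta_v(\Psi),\qquad\text{in particular}\quad\vartheta_v(S\Psi)=U\vartheta_v(\Psi).
\end{equation}
Choose a compact open subgroup $K_H^p\subset H(\A_f^p)$ fixing all the cosets $g_i\wt G(\widehat\Z^p)$, and put $\Gamma=H(\Q)\cap K_H^p$. This is a discrete cocompact subgroup of $H(\Q_p)$. Since $H$ commutes with $G$ and preserves $\pr$, the substitution $w\mapsto w\gamma$ gives
\begin{equation}\label{eq:Gamma}
\vartheta_v(\gamma\Psi)=\vartheta_v(\Psi),\qquad\gamma\in\Gamma.
\end{equation}

Let $\cC(\chi)$ be the space of $\Phi\in\cC$ with $\Phi(wm)=\chi(\nu(m))\Phi(w)$ for all $m\in M_0$.

\begin{prop}\label{prop:span}
Let $\kappa=(k+4,\chi)$ be arithmetic. Then $\ba(S_\kappa)$ is the span of the functions $\vartheta_v(\Phi\,t_\xi^k)$, where $v$ is a tame datum, $\Phi\in\cC(\chi)$ and $\xi\in\Xi(\Q_p)$. Moreover, for every $\varphi\in S_{k+4}$, the values $a_\varphi(w,g)$ with $g\in G(\A_f^p)$ are $p$-adically bounded.
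\end{prop}
\begin{proof}
We have $g\cdot\theta_k(g_0,\xi)=\theta_k(gg_0,\xi)$ for $g\in G(\A_f)$. Average $\theta_k(g_0,\xi)$ over $K^pN_0$, and then over $M_0$ against $\chi^{-1}\circ\nu$. By Theorem \ref{thm:Pollack}, these averages span $S_\kappa$. Averaging over $N_0$ does not change the coefficients indexed by $I$. So the expansion of the average is a nonzero multiple of $\vartheta_v(\Phi t_\xi^k)$, where $\Phi$ is the projection of $A_p(\cdot,g_{0,p})$ to $\cC(\chi)$. These projections span $\cC(\chi)$. The last assertion follows from Theorem \ref{thm:Pollack} and the boundedness of $A^p$ and of $A_p(\cdot,g_{0,p})t_\xi^k$.
\end{proof}

\subsection{The $q$-expansion principle}\label{sec:qexp}
\begin{prop}\label{prop:qexp}
If $\kappa=(\ell,\chi)$ is arithmetic and $h<\ell-5$, then $\ba$ is injective on $S_\kappa^{\leq h}$.
\end{prop}
\begin{proof}
Otherwise the kernel contains an eigenvector $\varphi$, with $U\varphi=\alpha\varphi$ and $\val(\alpha)\leq h$. Give $\mathfrak g(\Q_p)$ the norm defined by the Chevalley lattice. Let $E$ be a generator of $\mathfrak g_2$ of norm $1$, and put $Y(g)=\Ad(g_p^{-1})E$ for $g\in G(\A_f)$.

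Write $g_p=nmu$ with $n\in N(\Q_p)$, $m\in M(\Q_p)$ and $u\in G(\Z_p)$. Then $\|Y(g)\|=|\nu(m)|^{-1}$. Approximating $m$ by $\gamma\in M(\Q)$ with $\nu(\gamma)>0$, we get from \eqref{eq:equiv}
\begin{equation}\label{eq:cusps}
a_\varphi(w,g)=\psi_w(n)\,\nu(\gamma)^{-\ell-1}a_{u\varphi}(w\gamma,(\gamma^p)^{-1}g^p).
\end{equation}
There are finitely many forms $u\varphi$. So Proposition \ref{prop:span} gives a constant $C$ with
\begin{equation}\label{eq:growth}
|a_\varphi(w,g)|\leq C\,\|Y(g)\|^{\ell+1}\qquad\text{for all }w,g.
\end{equation}

Let $K'\subset G(\Z_p)$ be an open subgroup fixing $\varphi$. If $g_p=1$, then $a_\varphi(w,g)$ vanishes for $w\in W_0$ by assumption, and for $w\notin W_0$ by $N_0$-invariance. By \eqref{eq:cusps}, it therefore vanishes whenever $g_p\in P(\Q_p)K'$. Now $P$ is the stabilizer of the line through $E$, and the complement of $P(\Q_p)K'$ in $P(\Q_p)\backslash G(\Q_p)$ is compact. Write $Y_2$ for the component of $Y$ in $\mathfrak g_2$. We conclude that there is $\delta>0$ such that
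\begin{equation}\label{eq:away}
a_\varphi(w,g)\neq0\quad\Longrightarrow\quad\|Y(g)-Y(g)_2\|\geq\delta\,\|Y(g)\|.
\end{equation}

Fix any $w$ and $g$. For $j\geq1$,
\[
\alpha^ja_\varphi(w,g)=p^{(2\ell-4)j}\sum_{n\in N_0/z^jN_0z^{-j}}a_\varphi(w,gnz^j).
\]
We have $Y(gnz^j)=\Ad(z^{-j})Y(gn)$ and $\|Y(gn)\|=\|Y(g)\|$. The operator $\Ad(z^{-j})$ multiplies norms on $\mathfrak g_i$ by $p^{ij}$. So the components of $Y(gnz^j)$ outside $\mathfrak g_2$ have norm at most $p^j\|Y(g)\|$. By \eqref{eq:away}, every nonzero term of the sum satisfies $\|Y(gnz^j)\|\leq\delta^{-1}p^j\|Y(g)\|$. Then \eqref{eq:growth} gives
\[
|\alpha|^j\,|a_\varphi(w,g)|\leq C'p^{-(2\ell-4)j+(\ell+1)j}=C'p^{-(\ell-5)j},
\]
with $C'$ independent of $j$. Since $\val(\alpha)<\ell-5$, we get $a_\varphi(w,g)=0$. Thus $\varphi=0$, a contradiction.
\end{proof}

\subsection{A bound independent of the weight}
The next proposition is proved by the method of Hida \cite{Hi88} and Buzzard \cite{Bu01}.

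\begin{prop}\label{prop:bound}
For fixed $h$ and $s$, the dimension of $S_{(\ell,\chi)}^{\leq h}$ is bounded independently of $\ell$ and of the character $\chi$ of $(\Z/p^s)^\times$.
\end{prop}
\begin{proof}
We may shrink $K^p$ so that $K=K^pK(s)$ is neat. Let $Y_K$ be the locally symmetric space of level $K$. The discrete series $\pi_\ell$ has cohomology with coefficients in $V_\ell$ in degree $4$, and cuspidal cohomology injects into cohomology \cite{Bo}. So $S_\ell^K$ embeds Hecke equivariantly in $H^4(Y_K,V_\ell\otimes\C_p)$. By \eqref{eq:level}, it suffices to bound the number of eigenvalues of $U=p^{2\ell-4}[KzK]$ of valuation at most $h$ on this space.

Let $\cV$ be a $G(\Z_p)$-stable lattice in $V_\ell\otimes\Q_p$ that is the sum of its weight spaces. On $H^4(Y_K,\cV)$, the operator $U$ is the composite of a pullback, the map $d=p^{2\ell-4}z^{\pm1}$ on coefficients, and a trace from a level $K'\subset K$ independent of $\ell$. The sign depends on conventions and plays no role.

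The degrees of $V_\ell$ under $z$ lie between $-(2\ell-4)$ and $2\ell-4$. Each extreme piece is a line, which generates $V_\ell$ under a five-dimensional nilpotent Lie algebra. Thus $d$ acts on $\cV$ with eigenvalues $p^i$, $i\geq0$, and $p^i$ has multiplicity at most $\binom{i+5}{5}$.

Fix an integer $c>h$. The image of $d$ in $\cV/p^c$ has length bounded independently of $\ell$. Its composition factors are trivial, since $K'_p$ is a pro-$p$ group. Its cohomology on $Y_{K'}$ therefore has length at most some $D$ independent of $\ell$, and $U$ on $H^4(Y_K,\cV/p^c)$ factors through this cohomology. Hence at most $D$ elementary divisors of $U$ on $H^4(Y_K,\cV)/\mathrm{torsion}$ are not divisible by $p^c$. Suppose $j$ eigenvalues have valuation at most $h$. Since the Newton polygon lies above the Hodge polygon, $jh\geq c(j-D)$. So $j\leq cD/(c-h)$.
\end{proof}

\section{Hida families}

\subsection{The modules of families}
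Let $\langle x\rangle$ be the projection of $x\in\Z_p^\times$ to $1+2p\Z_p$. By a disc around $\kappa_0$ we mean a set $B=\{\kappa_0\langle\cdot\rangle^s:s\in\C_p,\ |s|\leq p^{-n}\}$ with $n\geq1$. Let $(R,\cM)$ be $(\Lambda,\cM^\ord)$ or $(\cO(B),\cM_B^{\leq h})$, and let $\bk:\Z_p^\times\to R^\times$ be the universal character.

In both cases $R$ is a noetherian unique factorization domain whose nonzero elements have finitely many zeros. It also has infinitely many arithmetic points with $\chi$ of bounded conductor. The Hecke stability of $\cM$ is clear from its definition. The following argument is essentially that of Wiles \cite{Wi}.

\begin{lem}\label{lem:free}
The module $\cM$ is free of finite rank. For $R=\Lambda$, its rank is bounded independently of $\cO$. If $F_1,\dots,F_r$ is a basis, the ideal generated by the $r\times r$ minors of the matrix $(F_j(i))_{j,\,i\in I}$ contains a power $p^c$. At every point $\kappa$, and for all $x_j\in\C_p$,
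\begin{equation}\label{eq:cramer}
\max_j|x_j|\leq C\,\Big\|\sum_jx_jF_{j,\kappa}\Big\|
\end{equation}
with $C$ independent of $\kappa$. For $R=\Lambda$ one can take $C=p^c$.
\end{lem}
\begin{proof}
Linearly independent elements of $\cM$ have a nonzero maximal minor, so they remain independent at all but finitely many points. Proposition \ref{prop:bound} then bounds the rank $r$. Evaluation at $r$ suitable indices embeds $\cM$ in $R^r$, so $\cM$ is finitely generated and torsion free.

Suppose that all the values of $F\in\cM$ are divisible by a nonzero $f\in R$. Then $F/f\in\cM$; for $R=\cO(B)$, boundedness holds because the Gauss norm is multiplicative. The ring $\cO(B)$ is a principal ideal domain, so $\cM$ is free in that case. For $\Lambda=\cO[[T]]$, the module $\cM/T\cM$ embeds in $\cF(\cO)$ and is therefore free over $\cO$. Since $T$ is not a zero divisor on $\cM$, it follows that $\cM$ is free.

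If a prime element $f$ divided all the maximal minors, then some $\sum_jf_jF_j$, with the $f_j$ not all divisible by $f$, would be divisible by $f$. This contradicts the previous paragraph. So the ideal of minors lies in no prime of height one, and it contains a power of $p$. Cramer's rule now gives \eqref{eq:cramer}.
\end{proof}

\subsection{The $\Lambda$-adic theta series}
\begin{prop}\label{prop:lift}
Let $\kappa_0$ be an arithmetic point of $\Lambda$. After a finite extension of $\cO$, the space $\ba(S_{\kappa_0}^\ord)$ is spanned by specializations $F_{\kappa_0}$ of elements $F\in\cF(\Lambda)$ such that $F_\kappa\in\ba(S_\kappa^\ord)$ at every arithmetic point $\kappa$.
\end{prop}
\begin{proof}
For arithmetic $\kappa$, the space $\ba(S_\kappa)\subset\cF(\C_p)$ is a union of finite dimensional $U$-stable spaces, and $\|U\|\leq1$. So $e=\lim_jU^{j!}$ exists on it, has norm at most $1$, and projects onto $\ba(S_\kappa^\ord)$. The limit therefore also exists on the closure of $\ba(S_\kappa)$. It maps the closure into $\ba(S_\kappa^\ord)$, because this space is finite dimensional and hence closed.

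Write $\kappa_0=(k_0+4,\chi_0)$. By Proposition \ref{prop:span}, it suffices to lift $e\,\vartheta_v(\Phi t^{k_0})$, where $t=t_\xi$ and $\Phi$ is the projection to $\cC(\chi_0)$ of some $A_p(\cdot,g)$. After rescaling $\Phi$ and enlarging $\cO$, we may assume that $\Phi t^{k_0}$ and $\kappa_0$ take values in $\cO$. Define $\Psi:\Omega_p\to\Lambda$ by
\[
\Psi(w)=\Phi(w)\,t(w)^{k_0}\,(\bk\kappa_0^{-1})(t(w))\quad\text{if }t(w)\neq0,
\]
and $\Psi(w)=0$ otherwise. Then $\Psi_{\kappa_0}=\Phi t^{k_0}$. At an arithmetic point $\kappa=(k+4,\chi)$,
\[
\Psi_\kappa=\sum_jp^{j(k_0-k)}\,\Phi_j\,t^k,\qquad\Phi_j=\Phi\cdot\mathbf 1_{\val(t)=j}\cdot(\chi\chi_0^{-1})(t).
\]
By Lemma \ref{lem:C} and the identity $t(wm)=\nu(m)t(w)$, each $\Phi_j$ lies in $\cC(\chi)$. The terms vanish for $j\ll0$. The $j$-th term has sup norm at most $\|\Phi\|p^{-jk_0}$, and $k_0>0$, so the series converges uniformly. By Proposition \ref{prop:span}, $\vartheta_v(\Psi)_\kappa$ lies in the closure of $\ba(S_\kappa)$.

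It remains to apply $e$ over $\Lambda$. We deduce convergence from convergence at a dense set of classical points, as in \cite[\S3.2]{Liu}. Choose distinct $\Z_p$-valued arithmetic points $\kappa_1,\kappa_2,\dots$, with kernels $\mathfrak p_1,\mathfrak p_2,\dots$ in $\Lambda$. Then $\Lambda=\varprojlim_n\Lambda/\mathfrak p_1\cdots\mathfrak p_n$ as topological rings, and evaluation embeds the $n$-th quotient as a lattice in $\cO^n$. For each $i\in I$, the sequence $(U^{j!}\vartheta_v(\Psi))(i)$ converges at every $\kappa_n$. Hence it converges in $\Lambda$ to some $F(i)$. Specialization is continuous, so $F_\kappa=e(\vartheta_v(\Psi)_\kappa)\in\ba(S_\kappa^\ord)$ at every arithmetic point. In particular $F_{\kappa_0}=e\,\vartheta_v(\Phi t^{k_0})$.
\end{proof}

\subsection{The control theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\cO$ so that the rank $r$ of $\cM^\ord$ is maximal, which is possible by Lemma \ref{lem:free}. Part (1) is contained in that lemma. Let $F_1,\dots,F_r$ be a basis.

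The two injectivity statements in (2) follow from Proposition \ref{prop:qexp}, since $0<\ell-5$, and from \eqref{eq:cramer}. Let $F$ be a family given by Proposition \ref{prop:lift}, defined over $\Lambda'=\Lambda\otimes_\cO\cO'$. By the maximality of $r$, it lies in the span of the $F_j$ over the fraction field of $\Lambda'$. By Cramer's rule and Lemma \ref{lem:free}, $p^cF\in\sum_j\Lambda'F_j$. So $\ba(S_\kappa^\ord)$ lies in the span of the $F_{j,\kappa}$ at every arithmetic point. The opposite inclusion holds outside a finite set $\Sigma$, by the definition of $\cM^\ord$. This proves (2).

For (3), write $\ba(\varphi)=\sum_jx_jF_{j,\kappa}$, and define $\varphi'$ by $\ba(\varphi')=\sum_jx_jF_{j,\kappa'}$. Every $f\in\Lambda$ satisfies $|f(\kappa)-f(\kappa')|\leq\sup_x|\kappa(x)-\kappa'(x)|$. The estimate follows from \eqref{eq:cramer}.
\end{proof}

\section{Families of small slope}\label{sec:coleman}
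In this section $\kappa_0=(k+4,\chi_0)$ is arithmetic and $0\leq h<k/2$. Put $\cS=\ba(S_{\kappa_0}^{\leq h})$, and let $e_h:\ba(S_{\kappa_0})\to\cS$ be the spectral projection for $U$.

\subsection{Reduction to the big cell}
The two reductions in the next proof correspond to the filtration of the Jacquet module of the minimal representation in \cite{MS}.

\begin{lem}\label{lem:reduce}
The space $\cS$ is spanned by the elements $e_h\vartheta_v(\Phi t_\xi^k)$ with $\Phi\in\cC(\chi_0)\cap C_c^\infty(\Omega_p)$ vanishing on $\Omega^1$. For fixed $v$ and $\xi$, such an element depends only on $\Phi|_{\Omega^2}$.
\end{lem}
\begin{proof}
We have $S(\Phi t_\xi^k)=p^{2k}(S\Phi)t_\xi^k$. By \eqref{eq:U}, replacing $\Phi$ by $(S-1)(S-p^4)\Phi$ has the effect of applying $p^{-4k}(U-p^{2k})(U-p^{2k+4})$ to $\vartheta_v(\Phi t_\xi^k)$. This operator is invertible on $\cS$. By Proposition \ref{prop:span} and Lemma \ref{lem:C}, the compactly supported $\Phi$ therefore suffice to span $\cS$.

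Every point of $\Omega^1$ is $M_0$-equivalent to a pair $(b,0)$, and $\nu$ maps the stabilizer of $(b,0)$ in $M_0$ onto $\Z_p^\times$. So if $\chi_0\neq1$, then $\Phi$ already vanishes on $\Omega^1$.

Suppose $\chi_0=1$. Choose integral matrices $\gamma_0,\dots,\gamma_p$ of determinant $p$ representing $M_0\,\mathrm{diag}(p,1)M_0/M_0$, and put $T\Phi=\sum_i\gamma_i\Phi$. For $w=(b,0)$, one of the points $w\gamma_i$ is $M_0$-equivalent to $pw$, and the other $p$ are equivalent to $w$. Thus $\Phi'=S(S-T+p)\Phi$ vanishes on $\Omega^1$, and it is still $M_0$-invariant with compact support. We have $W_0\,p\gamma_i\subset W_0$ and $\nu(p\gamma_i)=p^3$. So \eqref{eq:U} gives
\[
p^{4k}\vartheta_v(\Phi't_\xi^k)=(U^2-p^kU'+p^{2k+1}U)\,\vartheta_v(\Phi t_\xi^k),\qquad U'=\sum_i[p\gamma_i].
\]
The operator $U'$ commutes with $U$ and has norm at most $1$. It preserves $\ba(S_{\kappa_0})$ by Proposition \ref{prop:span}. The eigenvalues of $U^2$ on $\cS$ have valuation at most $2h<k$, so the operator in parentheses is invertible on $\cS$. This proves the first assertion.

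If $\Phi$ has compact support and vanishes on all of $\Omega^0$, then $\pr(\mathrm{supp}\,\Phi)$ misses $p^jW_0$ for large $j$. Hence $U^j\vartheta_v(\Phi t_\xi^k)=0$. Together with \eqref{eq:MS}, this proves the second assertion.
\end{proof}

Fix $\xi$ and put $t=t_\xi$. Let $Q\subset H(\Q_p)$ be the parabolic subgroup preserving the line through $t$, and let $N'$ be its unipotent radical. Write $t(wq)=\mu(q)t(w)$ for $q\in Q$. A point $w^0\in\Omega^2$ has $t(w^0)\neq0$ exactly when its plane is opposite to that of $\xi$. For such a point, the stabilizer $L$ of its plane in $Q$ is a Levi subgroup, and the Bruhat decomposition gives a homeomorphism
\begin{equation}\label{eq:cell}
N'\times M(\Q_p)\xrightarrow{\ \sim\ }\{w\in\Omega^2:t(w)\neq0\},\qquad(n,m)\mapsto w^0nm.
\end{equation}
Choose a Chevalley model of $H$ over $\Z_p$ adapted to $L\subset Q$. Let $N_0'\subset N'$ and $L_0\subset L$ be principal congruence subgroups, with $L_0$ so small that $w^0L_0\subset w^0M_0$. Put $Q_0=L_0N_0'$.

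Let $\tau$ be the value at $p$ of a central cocharacter of $L$ with positive weights on $\mathrm{Lie}\,N'$. It acts by a scalar on the plane of $w^0$, which is an irreducible $L$-module. So $w^0\tau=p^aw^0$ and $\mu(\tau)=p^{2a}$ for some integer $a$. Since $t$ is a highest weight vector for $Q$, we have $a\geq1$.

The set $\cU_0=w^0N_0'M_0$ is stable under $Q_0\times M_0$, and $|t|$ is constant on it. Choose a compact open set $\cU\subset\Omega_p$ with these two properties and with $\cU\cap\Omega^0=\cU_0$.

\begin{lem}\label{lem:cell}
As all these choices vary, the elements $e_h\vartheta_v(\mathbf 1_\cU\,\chi_0(t)\,t^k)$ span $\cS$.
\end{lem}
\begin{proof}
Start with an element as in Lemma \ref{lem:reduce}. Any locally constant, compactly supported, $\chi_0$-equivariant function on $\Omega^2$ extends to a function $\Phi$ as in that lemma. So we may decompose $\Phi|_{\Omega^2}$ by a partition of unity on the compact variety of amber planes.

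The $\xi'$ opposite to a given plane are Zariski dense in $\Xi$. Hence $t_\xi^k$ is a linear combination of finitely many $t_{\xi'}^k$ with such $\xi'$, and these $\xi'$ remain opposite to all nearby planes. We may thus assume that $t\neq0$ on the support of $\Phi|_{\Omega^2}$.

By \eqref{eq:cell}, $\Phi|_{\Omega^2}$ is then a linear combination of restrictions of $\chi_0(t)$ to sets $w^0N_0'nmM_0$, for $N_0'$ small enough. Replacing $w^0$ by $w^0nm$, and conjugating the other choices by $n$, turns such a set into $\cU_0$.
\end{proof}

By \eqref{eq:cell}, the set $p^{-a}\cU_0$ is the disjoint union of the sets $\cU_0\tau^{-1}n^{-1}$, for $n\in N_0'/\tau N_0'\tau^{-1}$. Therefore
\begin{equation}\label{eq:match}
S^a\mathbf 1_\cU=\sum_{n\in N_0'/\tau N_0'\tau^{-1}}n\tau\cdot\mathbf 1_\cU
\end{equation}
holds on $\Omega^0$. Both sides lie in $C_c^\infty(\Omega_p)$, so it holds on $\pr^{-1}(p^jW_0)$ for some $j$. After replacing $\cU$ by $p^{-j}\cU$, it holds on $\pr^{-1}(W_0)$. This replacement changes the element in Lemma \ref{lem:cell} by a nonzero multiple of $U^j$.

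\subsection{Comparison with a compact operator on $F_4$}
\begin{prop}\label{prop:compact}
Suppose that \eqref{eq:match} holds on $\pr^{-1}(W_0)$. For a sufficiently small disc $B$ around $\kappa_0$, there exists $F\in\cF(\cO(B))$ such that $F_{\kappa_0}=e_h\vartheta_v(\mathbf 1_\cU\chi_0(t)t^k)$ and $F_\kappa\in\ba(S_\kappa^{\leq h})$ at every arithmetic $\kappa\in B$.
\end{prop}
\begin{proof}
Put $R=\cO(B)$. Let $\bk'$ be the character $x\mapsto\bk(x)x^{-4}$ of $\Z_p^\times$, and put $\Psi=\mathbf 1_\cU\,\bk'(t)$. At an arithmetic point $\kappa=(\ell,\chi)$, the function $\Psi_\kappa$ is a nonzero multiple of $\mathbf 1_\cU\chi(t)t^{\ell-4}$. So $\vartheta_v(\Psi)_\kappa\in\ba(S_\kappa)$ by Proposition \ref{prop:span}.

Define $f:H(\Q_p)\to\cF(R)$ by $f(y)=\vartheta_v(y\Psi)$, and put $\eta=\bk'\circ\mu$. The function $\bk'(t)$ is invariant under $S$, $N'$ and $\tau$. So \eqref{eq:U}, \eqref{eq:Gamma} and \eqref{eq:match} give
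\begin{equation}\label{eq:f}
f(\gamma yq)=\eta(q)f(y)\quad(\gamma\in\Gamma,\ q\in Q_0),\qquad U^af(y)=\sum_{n\in N_0'/\tau N_0'\tau^{-1}}f(yn\tau).
\end{equation}

We place the coefficients of $f$ in a module of overconvergent forms on $H$, of the kind studied in \cite{Lo}. Take a principal congruence subgroup $K_1$ of $H(\Z_p)$, with Iwahori factorization $\bar N_1L_1N_1$, and regard the three factors as polydiscs. Choose $K_1$ so small that:
\begin{enumerate}
\item[--] $K_1$ is torsion free and preserves $\cU$,
\item[--] $L_1\subset L_0$ and $N_1\subset\tau N_0'\tau^{-1}$, and $\eta$ is analytic on $L_1$,
\item[--] $\bar n\mapsto\bk'(t(w\bar n)/t(w))$ is a convergent power series on $\bar N_1$, uniformly for $w\in\cU$.
\end{enumerate}
The last condition can be met because $|t|$ is constant on the compact set $\cU$.

Let $\cA$ be the Banach $R$-module of functions $\alpha:\Gamma\backslash H(\Q_p)\to R$ such that $\alpha(yq)=\eta(q)\alpha(y)$ for $q\in Q_0$, and such that each $\bar n\mapsto\alpha(y\bar n)$ is a convergent power series on $\bar N_1$. If we impose equivariance only under $L_1N_1$, we get a sum of copies of $R\langle\bar N_1\rangle$ indexed by the finite set $\Gamma\backslash H(\Q_p)/K_1$. The module $\cA$ is a direct summand of this sum, cut out by the finite group $Q_0/L_1N_1$. Since $\vartheta_v$ does not increase norms, the functions $f_i:y\mapsto f(y)(i)$, for $i\in I$, form a bounded subset of $\cA$.

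Put $\mathbf u\alpha(y)=\sum_n\alpha(yn\tau)$, with $n$ as in \eqref{eq:f}. For $\bar n\in\bar N_1$, write $n^{-1}\bar nn=\bar n'l'n'$ according to the Iwahori factorization. The three factors are analytic functions of $\bar n$, and
\[
\alpha(y\bar nn\tau)=\eta(l')\,\alpha(yn\tau\cdot\tau^{-1}\bar n'\tau).
\]
Conjugation by $\tau^{-1}$ maps $\bar N_1$ into a polydisc all of whose radii are strictly smaller. So $\mathbf u$ is a compact operator on $\cA$.

We apply Riesz theory for compact operators (\cite[\S\S A4--A5]{Col}, \cite[Theorem 3.3]{Bu07}). After shrinking $B$, there is a $\mathbf u$-stable decomposition $\cA=\cA'\oplus\cA''$ with the following properties:
\begin{enumerate}
\item[--] $\cA'$ is killed by a monic polynomial in $\mathbf u$ whose roots have valuation at most $ah$ at every point of $B$,
\item[--] $\mathbf u$ has spectral radius less than $p^{-ah}$ on the fiber of $\cA''$ at $\kappa_0$,
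\item[--] the projection onto $\cA'$ is the limit in operator norm of polynomials $P_j(\mathbf u)$ over $R$.
\end{enumerate}
Let $F(i)$ be the value at $1$ of the projection of $f_i$ to $\cA'$. By \eqref{eq:f} and the boundedness of the $f_i$,
\[
F=\lim_jP_j(U^a)f(1)\quad\text{in }\cF(R).
\]

At an arithmetic point $\kappa$, the element $f(1)_\kappa$ lies in a finite dimensional $U$-stable subspace of $\ba(S_\kappa)$. Hence so does $F_\kappa$. By the first property, $F_\kappa$ has slopes at most $h$, so $F_\kappa\in\ba(S_\kappa^{\leq h})$. By the second, $\|U^{aj}(f(1)-F)_{\kappa_0}\|=o(p^{-ahj})$, so $e_h(f(1)-F)_{\kappa_0}=0$. Thus $F_{\kappa_0}=e_hf(1)_{\kappa_0}$, and a constant multiple of $F$ has the required properties.
\end{proof}

\subsection{The families of small slope and the eigenfamilies}
\begin{proof}[Proof of Theorem \ref{thm:slope}]
Since $h<(\ell_0-4)/2\leq\ell_0-5$, the injectivity of $\ba$ follows from Proposition \ref{prop:qexp}. Freeness is Lemma \ref{lem:free}.

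Consider the subspace of $\cS$ formed by the values $F_{\kappa_0}$, where $F\in\cF(\cO(B))$ for some disc $B$ and $F_\kappa\in\ba(S_\kappa^{\leq h})$ at all arithmetic $\kappa\in B$. This subspace is $U$-stable. It is also $U^{-1}$-stable, because $U$ is invertible on the finite dimensional space $\cS$. By Proposition \ref{prop:compact}, it contains the image of each element in Lemma \ref{lem:cell} under some power of $U$. So it equals $\cS$. Finally, take $B$ small enough for a basis of $\cS$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eigen}]
By the two theorems and \eqref{eq:cramer}, $\ba(\varphi)$ is a nonzero eigenvector in $\cM\otimes_{R,\kappa_0}\C_p$. It defines a point $x_0$ of $\bT$. Let $\bI$ be the quotient of $\bT$ by a minimal prime contained in $\ker x_0$. Since $\bT$ is finite and torsion free over $R$, the domain $\bI$ is a finite extension of $R$.

As $\bT$ acts faithfully on $\cM$, there is an eigenvector in $\cM\otimes_R\mathrm{Frac}(\bI)$ for the character $\bT\to\bI$. Clearing denominators gives $F$. A nonzero element of $\bI$ vanishes at finitely many points. Hence, at all but finitely many points $x$ of arithmetic weight, $F_x$ is nonzero and is the expansion of a classical form to which Proposition \ref{prop:qexp} applies. That form is therefore an eigenform.

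Suppose now that $\bT$ is unramified over $R$ at $x_0$, and let $\mathfrak k$ be the kernel of $\bT\otimes_R\bI\to\bI$. Then $\mathfrak k=\mathfrak k^2$ locally at $(x_0,x_0)$. By Nakayama's lemma, there exists $b\in\bT\otimes_R\bI$ with $b\mathfrak k=0$ and $b(x_0,x_0)\neq0$. Choose a $\C_p$-linear combination $F'$ of elements of $\cM$ with $F'_{\kappa_0}=\ba(\varphi)$. Then $b(x_0,x_0)^{-1}bF'$ is an eigenvector whose specialization at $x_0$ is $\ba(\varphi)$.
\end{proof}

\end{document}
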